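\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\Tmf}{\mathrm{Tmf}}
\newcommand{\MUR}{MU_{\mathbb{R}}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\title[The failure of chromatic splitting at every prime]{Detecting the failure of chromatic splitting at every prime using higher real $K$-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The weak form of Hopkins' chromatic splitting conjecture asserts that $L_{n-1}S_p$ is a retract of $L_{n-1}L_{K(n)}S$. It is a theorem for $n \le 2$. We show that at every prime it fails for infinitely many $n$. At the prime $2$ it fails for all odd $n \ge 11$, and at an odd prime it fails for all $n > 4(p-1)$ not divisible by $p-1$. It also fails for $n = p = 3$.
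\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a prime $p$, let $S_p$ be the $p$-complete sphere spectrum, and let $L_n$ denote localization with respect to the Johnson-Wilson spectrum $E(n)$. The $n$th stage of the chromatic tower is the homotopy pullback of the diagram
$$ L_{n-1}S_p \xrightarrow{\iota} L_{n-1}L_{K(n)}S \leftarrow L_{K(n)}S. $$
The map $\iota$ therefore governs how the $K(n)$-local sphere is attached to the lower stages. This paper is about the following question:
$$ \text{\it For which $n$ and $p$ does $\iota$ admit a retraction?} $$

Hopkins' \emph{chromatic splitting conjecture}, recorded by Hovey \cite{Hovey}, predicts an explicit wedge decomposition of $L_{n-1}L_{K(n)}S$ in which $\iota$ is the inclusion of a summand. The \emph{weak chromatic splitting conjecture} keeps only the prediction that $\iota$ splits (see \cite{BB} for a survey).

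Both forms hold for $n = 1$. For $n = 2$ they hold when $p \ge 5$, by the computations of Shimomura and Yabe \cite{SY}, and when $p = 3$, by the work of Goerss, Henn, and Mahowald \cite{GHM}. Beaudry \cite{Beaudry} showed that the predicted decomposition is wrong for $n = p = 2$, but Beaudry, Goerss, and Henn \cite{BGH} showed that $\iota$ still splits there.

The closest earlier work known to us is a 2026 preprint of OpenAI. As we recall it, it gives counterexamples to the weak conjecture at height $p$ for $p \ge 5$, and at height $p+1$ for $p \ge 7$. It does so by comparing powers of $\beta_1$, and exponents of descent, with the cohomological dimension of the Morava stabilizer group. We report this from memory and use none of its results. The idea of that comparison should be credited to it, and we claim nothing in those cases. Powers of a fixed element of $\pi_*S$ can only reach finitely many heights in this way, by Nishida's nilpotence theorem. At the prime $2$ there is a further difficulty: the stabilizer group has infinite cohomological dimension at every height.

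Very little is known about $\pi_*L_{K(n)}S$ for $n \ge 3$. Our way around this resembles that of Behrens, Hill, Hopkins, and Mahowald \cite{BHHM} in their search for exotic spheres. Instead of computing a group, they exhibit one element of it, often a power of a familiar class such as $\bar\kappa$, and detect it in the Hurewicz image of $\tmf$ or a related spectrum. We will likewise exhibit one class which is non-trivial at height less than $n$, but which would have to vanish if $\iota$ were split. We use two kinds of classes:
\begin{enumerate}
\item The product $\beta_1^5$ at the prime $3$, which is detected at height $2$.
\item Powers of an Euler class, which we detect in analogs of $\Tmf$ of large height.
\end{enumerate}
Recall that $\pi_i\Tmf = 0$ for $-20 \le i \le -1$. The detection in (2) comes from a similar gap, whose length grows exponentially with the height.

Our main result is as follows.

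\begin{thm}\label{thm:main}
The spectrum $L_{n-1}S_p$ is not a retract of $L_{n-1}L_{K(n)}S$ in each of the following cases:
\begin{enumerate}
\item $p = 2$, and $n \ge 11$ is odd;
\item $p = 3$ and $n = 3$;
\item $p$ is odd, $n > 4(p-1)$, and $p-1$ does not divide $n$.
\end{enumerate}
\end{thm}

\begin{cor}
At every prime, the weak chromatic splitting conjecture fails at infinitely many heights. The least height at which it fails for some prime is $3$.
\end{cor}

Most of the work goes into the prime $2$. There we descend from $E_n^{hC_2}$ rather than from $E_n$, and the detecting spectra are built from the norms of Real bordism of Hill, Hopkins, and Ravenel \cite{HHR}. Our method says nothing about even heights at the prime $2$, or about heights divisible by $p-1$ at odd primes.

\subsection*{Organization of the paper}$\quad$

In Section~\ref{sec:descent}, we recall how finite cohomological dimension bounds the length of a resolution of the $K(n)$-local sphere.

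In Section~\ref{sec:beta}, we use $\beta_1^5$ to treat the case $n = p = 3$.

In Section~\ref{sec:strategy}, we introduce the Euler class. We reduce the remaining cases to two tasks: finding a unit which is a transfer, and finding a long gap in the homotopy groups of a detecting spectrum.

In Section~\ref{sec:odd}, we carry out both tasks at odd primes.

In Section~\ref{sec:even}, we collect the facts we need about strongly even $C_2$-spectra.

In Sections~\ref{sec:transfer} and \ref{sec:gap}, we carry out the two tasks at the prime $2$.

In Section~\ref{sec:table}, we compare the resulting bounds, finish the proof of Theorem~\ref{thm:main}, and tabulate the first counterexamples.

\subsection*{Conventions}

All spectra are $p$-local. We let $E_n$ denote the Morava $E$-theory of the Honda formal group over $\FF_{p^n}$. It is an $E_\infty$-ring with an action of $\GG_n = \MS_n \rtimes \mathrm{Gal}(\FF_{p^n}/\FF_p)$, where $\MS_n$ is the group of units in the maximal order of the division algebra $D_n$ of invariant $1/n$ over $\QQ_p$. We use freely that $L_n$ is smashing \cite{Orange}.

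A \emph{spectrum with $G$-action} is a Borel equivariant spectrum, whereas a \emph{$G$-spectrum} is a genuine one. Spectra with no specified action are given the trivial action. We write $\sigma$ for the sign representation of $C_2$ and $\rho = 1+\sigma$. The underlying homotopy groups of an equivariant spectrum are denoted $\pi_*$, and the equivariant ones $\pi^{C_2}_\star$.

\section{Descent for the $K(n)$-local sphere}\label{sec:descent}

We shall say that a height $n$ is \emph{admissible} if either $p$ is odd and $p-1$ does not divide $n$, or $p = 2$ and $n$ is odd. Define a central subgroup of $\GG_n$ by
$$ Z = \begin{cases} \{1\}, & p \text{ odd}, \\ \{\pm 1\}, & p = 2, \end{cases} $$
and let $N = E_n^{hZ}$. Let $I$ be the fiber of the unit $L_{K(n)}S \rightarrow N$, and let $I^s$ be its $s$-fold $K(n)$-local smash power. The tower $\{I^s\}$ is the canonical $K(n)$-local $N$-based Adams resolution of the sphere.

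\begin{thm}[Devinatz-Hopkins \cite{DH}, Devinatz \cite{Devinatz}]\label{thm:DH}
For every spectrum $W$, the spectral sequence obtained by mapping $W$ into this tower converges strongly, and takes the form
$$ H^s_c(\GG_n/Z; N^tW) \Rightarrow (L_{K(n)}S)^{s+t}W. $$
Here $N^tW$ carries its natural profinite topology.
\end{thm}

\begin{prop}\label{prop:descent}
If $n$ is admissible, then the map $I^{n^2+1} \rightarrow L_{K(n)}S$ is null. Consequently $L_{K(n)}S$ is a retract of a spectrum having a finite filtration with $n^2+1$ quotients, each of which is an $N$-module.
\end{prop}

\begin{proof}
By the theorems of Lazard and Serre \cite{Serre}, a compact $p$-adic Lie group without elements of order $p$ has $p$-cohomological dimension equal to its dimension. The group $\GG_n$ has dimension $n^2$, and the degree over $\QQ_p$ of any subfield of $D_n$ containing $\QQ_p$ divides $n$.

Suppose $p$ is odd. Then $D_n$ contains no primitive $p$th root of unity, so $\MS_n$ has cohomological dimension $n^2$. The Galois group acts semilinearly on the $W(\FF_{p^n})$-modules $H^s_c(\MS_n; E_n^tW)$, and so contributes no higher cohomology.

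Suppose $p = 2$. The Galois group has odd order, so an element of order $2$ in $\GG_n/Z$ would be represented by a square root of $-1$ in $D_n$. There is none, since $n$ is odd.

In both cases the $E_2$-term of Theorem~\ref{thm:DH} vanishes for $s > n^2$. Take $W = I^{n^2+1}$. The map in question has Adams filtration at least $n^2+1$, so it is null by strong convergence. Thus $L_{K(n)}S$ is a retract of its cofiber, which is filtered with quotients $L_{K(n)}(N \wedge I^s)$ for $0 \le s \le n^2$.
\end{proof}

\section{Powers of $\beta_1$}\label{sec:beta}

At the prime $3$, the product $\beta_1^5 \in \pi_{50}S$ behaves like the class $\bar\kappa^6$ in \cite{BHHM}: its image in $\tmf$ is zero, and yet it is detected at height $2$. We use the following case of Shimomura's computation of the products $\beta_1^4\beta_{9t+1}$ in the $E(2)$-local sphere.

\begin{thm}[Shimomura \cite{Shimomura}]\label{thm:shim}
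For $p = 3$, the image of $\beta_1^5$ in $\pi_{50}L_2S$ is non-zero.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $n = p = 3$; this height is admissible. The element $\beta_1$ has Adams-Novikov filtration $2$, so its image in $\pi_*L_{K(3)}S$ lifts to $I^2$. Therefore $\beta_1^5$ lifts to $I^{10}$, and by Proposition~\ref{prop:descent} it is zero in $\pi_*L_{K(3)}S$. It follows that $\beta_1^5$ annihilates the homotopy groups of $L_2L_{K(3)}S$, and those of any retract. By Theorem~\ref{thm:shim}, it does not annihilate the unit in
$$ \pi_*L_2S_3 \cong \pi_*L_2S \otimes \ZZ_3. \qedhere $$
\end{proof}

\begin{rmk}\label{rmk:large}
Hopkins and Miller showed that $\beta_1^{(p-1)^2}$ is non-zero in $\pi_*E_{p-1}^{hC_p}$ (see \cite{Nave}). The same argument therefore applies when $p \le n < \sqrt{2}(p-1)$. This range contains the earlier counterexamples recalled in the introduction. It is empty for $p < 5$.
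\end{rmk}

\section{The strategy for large heights}\label{sec:strategy}

Let $G = C_p$ if $p$ is odd, and let $G = C_4$ if $p = 2$. Let $\gamma$ be a generator of $G$, and let $G' < G$ be the subgroup of index $p$. Define the \emph{Euler class} $b$ by the cofiber sequence of spectra with $G$-action
$$ G/G'_+ \rightarrow S \xrightarrow{b} C. $$
The underlying spectrum of $C$ is a wedge of $p-1$ circles. For a spectrum $M$ with $G$-action, we say that \emph{$b^r$ is null on $M$} if the map
$$ b^{\wedge r} \wedge 1 : M \rightarrow C^{\wedge r} \wedge M $$
is equivariantly null. Given an equivariant map $u: S \rightarrow M$, we write $b^ru$ for the resulting element of $\pi_0(C^{\wedge r} \wedge M)^{hG}$.

\subsection*{Transfers give an upper bound}

\begin{prop}\label{prop:upper}
Let $n$ be admissible, and let $A$ be an $E_\infty$-ring with $G$-action. Suppose that the image of the transfer
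$$ \tr_{G'}^G : \pi_0(A \wedge N)^{hG'} \rightarrow \pi_0(A \wedge N)^{hG} $$
contains a unit. If $L_{n-1}S_p$ is a retract of $L_{n-1}L_{K(n)}S$, then $b^{n^2+1}$ is null on $A \wedge L_{n-1}S_p$.
\end{prop}

\begin{proof}
Multiplication by a transfer factors as a composite of equivariant $A \wedge N$-module maps
$$ A \wedge N \rightarrow G/G'_+ \wedge A \wedge N \rightarrow A \wedge N. $$
The hypothesis thus implies that the second map has a section. Hence $b \wedge 1$ is null as a map of $A \wedge N$-modules, and $b$ is null on $A \wedge M$ for every $N$-module $M$.

Suppose that $M' \rightarrow M \rightarrow M''$ is a cofiber sequence of spectra with $G$-action, that $b^i$ is null on $M'$, and that $b^j$ is null on $M''$. Then the map $M \rightarrow C^{\wedge j} \wedge M$ lifts to $C^{\wedge j} \wedge M'$, so $b^{i+j}$ is null on $M$. Nullity of $b^r$ also passes to retracts. By Proposition~\ref{prop:descent}, $b^{n^2+1}$ is null on $A \wedge L_{K(n)}S$. Smashing with $L_{n-1}S$, we find that it is null on $A \wedge L_{n-1}L_{K(n)}S$, and therefore on the retract $A \wedge L_{n-1}S_p$.
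\end{proof}

An element of $\pi_0R^{hG}$ is a unit as soon as its image in $\pi_0R$ is. To verify the hypothesis of Proposition~\ref{prop:upper} we will use the following fact from the Galois theory of rings.

\begin{lem}[{\cite[Thm.~1.3, Lem.~1.6]{CHR}}]\label{lem:CHR}
Let $G$ act on a commutative ring $\Lambda$. Suppose that for each $g \ne 1$ there is no homomorphism $\phi$ from $\Lambda$ to a field with $\phi \circ g = \phi$. Then $\sum_{g \in G} gy = 1$ for some $y \in \Lambda$.
\end{lem}

\subsection*{Gaps give a lower bound}

The map $b$ is pulled back from $G/G' = C_p$, so it makes sense for spectra with $C_p$-action at every prime.

\begin{lem}\label{lem:gap}
Let $Y$ be a spectrum with $C_p$-action, and let $u: S \rightarrow Y$ be equivariant. Suppose that
\begin{enumerate}
\item $\pi_iY = 0$ for $-d \le i \le -1$, and
\item there is a $C_p$-invariant homomorphism $\pi_0Y \rightarrow \FF_p$ which sends $u$ to $1$.
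\end{enumerate}
Then $b^ru \ne 0$ for $r \le d+1$.
\end{lem}

\begin{proof}
The map $u$ lifts equivariantly to the connective cover $\tau_{\ge 0}Y$. The homotopy groups of $C^{\wedge r} \wedge \tau_{<0}Y$ lie in degrees at most $r-d-1 \le 0$, and so do those of its homotopy fixed points. The map
$$ \pi_0(C^{\wedge r} \wedge \tau_{\ge 0}Y)^{hC_p} \rightarrow \pi_0(C^{\wedge r} \wedge Y)^{hC_p} $$
is therefore injective. By (2) there is an equivariant map $\tau_{\ge 0}Y \rightarrow H\FF_p$ sending $u$ to $1$, so it suffices to treat $Y = H\FF_p$. The fiber of $b$ is induced, so $b$ is an equivalence on Tate spectra. Under this equivalence $b^r \cdot 1$ corresponds to $1 \in \widehat{H}^0(C_p; \FF_p)$, which is non-zero.
\end{proof}

Thus, to contradict the conjecture at height $n$, we look for a gap of length $d \ge n^2$ in a spectrum of height less than $n$.

\section{The odd primes}\label{sec:odd}

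In this section $p$ is odd, $f \ge 1$, $h = f(p-1)$, and $E = E_h$. We have
$$ E_* = W(\FF_{p^h})[[u_1, \ldots, u_{h-1}]][u^{\pm 1}], \qquad |u| = -2. $$
Let $\mf{m}$ be the maximal ideal of $E_0$. The universal deformation $F$ has $p$-series
$$ [p]_F(x) = px +_F u_1x^p +_F \cdots +_F u_{h-1}x^{p^{h-1}} +_F x^{p^h}. $$
Let $\mu \subset \MS_h$ be the group of Teichm\"uller lifts of $\FF_{p^f}^\times$. An element $\omega \in \mu$ acts by
\begin{equation}\label{eq:mu}
\omega(u) = \omega u, \qquad \omega(u_k) = \omega^{p^k-1}u_k.
\end{equation}

The centralizer of $\QQ_p(\mu)$ in $D_h$ is a central division algebra of index $p-1$ over $\QQ_p(\mu)$, so it contains a primitive $p$th root of unity $\gamma$. This gives an action of $G \times \mu$ on $E$. The action of $\gamma$ comes with an isomorphism $g: \gamma_*F \rightarrow F$, whose reduction modulo $\mf{m}$ is the automorphism
$$ \gamma = \sum_{j \ge 0} a_j\Pi^j $$
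of the Honda formal group. Here $\Pi$ is the endomorphism $x \mapsto x^p$, and the $a_j$ are Teichm\"uller digits. Since $\gamma$ commutes with $\mu$, we have $a_j = 0$ unless $f$ divides $j$. Since $\gamma - 1$ has valuation $1/(p-1) = f/h$, we have $a_0 = 1$ and $a_f \ne 0$.

Hill, Hopkins, and Ravenel have announced a description of the homotopy fixed point spectral sequence of this $C_p$-action. We need much less, and give direct arguments.

\subsection*{The transfer}

\begin{lem}\label{lem:oddtransfer}
For every $n$, the ring spectrum $A = E$ satisfies the transfer hypothesis of Proposition~\ref{prop:upper}.
\end{lem}

\begin{proof}
By Landweber exactness, a homomorphism from $\Lambda = \pi_0(E \wedge E_n)$ to a field consists of homomorphisms $\phi_1$ and $\phi_2$ out of $\pi_0E$ and $\pi_0E_n$, together with an isomorphism between the two resulting formal groups. The element $\gamma$ replaces $\phi_1$ by $\phi_1 \circ \gamma$ and composes the isomorphism with $(\phi_1)_*g$. If the triple is fixed, then the coefficients of $g(x) - x$ lie in $\ker \phi_1 \subseteq \mf{m}$. This is impossible, as $\gamma \ne 1$. The same holds for the other generators of $G$. Lemma~\ref{lem:CHR} gives an element of $\Lambda$ of trace $1$, and its transfer is a unit.
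\end{proof}

\subsection*{The gap}

For $1 \le i \le f-1$ define
$$ x_i = u_{i+(p-2)f}\, u^{1-p^i} \in \pi_{2(p^i-1)}E. $$
By (\ref{eq:mu}), these elements are fixed by $\mu$, and hence so are their conjugates $\gamma^jx_i$. Let $\mf{a} \subset E_0$ be the ideal generated by the $u_k$ with $k$ not divisible by $f$.

\begin{lem}\label{lem:regular}
The elements $\gamma^jx_i$, for $1 \le i \le f-1$ and $0 \le j \le p-2$, form a regular sequence which generates $\mf{a}E_*$.
\end{lem}

\begin{proof}
Write $\gamma^jx_i = y_{ij}u^{1-p^i}$. Then $y_{ij} \in E_0$ is an eigenvector for a non-trivial character of $\mu$. Since $\mu$ acts trivially on $E_0/\mf{a}$, it follows that $y_{ij} \in \mf{a}$.

Now reduce the identity $g([p]_{\gamma_*F}(x)) = [p]_F(g(x))$ modulo $(p, \mf{m}^2, x^{p^h})$. The Honda formal group law is additive below degree $p^h$, so we obtain
$$ \gamma(u_k) \equiv \sum_{l=1}^{k} a_{k-l}^{p^l}\, u_l \pmod{p, \mf{m}^2}. $$
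As $a_0 = 1$ and $a_f \ne 0$, the element $\gamma$ acts by a single unipotent Jordan block on the span of
$$ u_i, \: u_{i+f}, \: \ldots, \: u_{i+(p-2)f} $$
in $\mf{m}/(p, \mf{m}^2)$, and the last of these is a cyclic vector. We also have $\gamma(u) \equiv u$ modulo $\mf{m}$. Therefore the $y_{ij}$ form a basis of $\mf{a}/\mf{m}\mf{a}$. They generate $\mf{a}$ by Nakayama's lemma, and they are part of a regular system of parameters of $E_0$.
\end{proof}

\begin{prop}\label{prop:oddgap}
Let
$$ d(p,f) = 2p^f - 3 - \sum_{i=1}^{f-1}(2p^i-1). $$
Then $b^r \cdot 1 \ne 0$ in $\pi_0(C^{\wedge r} \wedge E)^{hG}$ for $r \le d(p,f)+1$.
\end{prop}

\begin{proof}
The order of $\mu$ is prime to $p$, so $x_i$ lifts to $\pi_*E^{h\mu}$, and its cofiber $E/x_i$ is a $\mu$-equivariant $E$-module. Form the indexed smash product over $E$
$$ Q = \bigwedge_{i=1}^{f-1} \bigwedge_{j=0}^{p-1} E/\gamma^jx_i. $$
That is, take the norm from $\mu$ to $G \times \mu$ of $E/(x_1, \ldots, x_{f-1})$ in the symmetric monoidal category of $E$-modules. Then $Q$ has an action of $G \times \mu$, and there is an equivariant map $E \rightarrow Q$. Let $Y = Q^{h\mu}$. This is a $G$-equivariant retract of $Q$, so it suffices to apply Lemma~\ref{lem:gap} to the image of $1$ in $Y$.

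Let $Q_0$ be the smash product of the factors with $j \le p-2$. By Lemma~\ref{lem:regular}, $\pi_*Q_0 = (E_0/\mf{a})[u^{\pm 1}]$. By (\ref{eq:mu}), $\pi_*Q_0^{h\mu}$ is concentrated in degrees divisible by $2(p^f-1)$. The remaining $f-1$ factors give the underlying spectrum of $Y$ a finite filtration with quotients
$$ \Sigma^{e(J)}Q_0^{h\mu}, \qquad J \subseteq \{1, \ldots, f-1\}, \quad e(J) = \sum_{i \in J}(2p^i-1). $$
The largest value of $e(J)$ is $2(p^f-1) - d(p,f) - 1$, and $d(p,f) > 0$. Hence $\pi_iY = 0$ for $-d(p,f) \le i \le -1$.

For non-empty $J$ we have $1 < e(J) < 2(p^f-1)$, so the corresponding quotient has no homotopy in degrees $0$ and $1$. The $G$-equivariant map $E_0^\mu \rightarrow \pi_0Y$ therefore identifies $\pi_0Y$ with $E_0/\mf{a}$. This maps onto the residue field $\FF_{p^h}$, on which $G$ acts trivially. Composing with an additive retraction $\FF_{p^h} \rightarrow \FF_p$ verifies the second hypothesis of Lemma~\ref{lem:gap}.
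\end{proof}

\begin{cor}\label{cor:odd}
Suppose that $n$ is admissible, $f(p-1) < n$, and $d(p,f) \ge n^2$. Then $L_{n-1}S_p$ is not a retract of $L_{n-1}L_{K(n)}S$.
\end{cor}

\begin{proof}
Otherwise $b^{n^2+1}$ is null on $E \wedge L_{n-1}S_p$, by Proposition~\ref{prop:upper} and Lemma~\ref{lem:oddtransfer}. Since $h < n$, the $K(h)$-localization of this spectrum is $E$. Thus $b^{n^2+1}$ is null on $E$, contradicting Proposition~\ref{prop:oddgap}.
\end{proof}

\section{Useful facts about strongly even spectra}\label{sec:even}

From here until Section~\ref{sec:table} we take $p = 2$. Following Hill and Meier \cite{HM}, a $C_2$-spectrum $X$ is \emph{strongly even} if, for all $k \in \ZZ$,
$$ \pi_{2k-1}X = 0, \qquad \pi^{C_2}_{k\rho-1}X = 0, $$
and the restriction $\pi^{C_2}_{k\rho}X \rightarrow \pi_{2k}X$ is an isomorphism. We write $\bar{y}$ for the lift of $y \in \pi_{2k}X$. This property is preserved by filtered colimits, by suspension by multiples of $\rho$, and by smashing with $S_2$, which is the Moore spectrum of $\ZZ_2$.

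The Real bordism spectrum $\MUR$ is strongly even. For a Real oriented ring spectrum $R$, we have
\begin{equation}\label{eq:thom}
\pi^{C_2}_\star(R \wedge \MUR) = (\pi_\star^{C_2}R)[\bar{b}_1, \bar{b}_2, \ldots], \qquad |\bar{b}_i| = i\rho,
\end{equation}
where the $\bar{b}_i$ lift the usual generators \cite{Araki}, \cite{HK}. In particular $\MUR \wedge \MUR$ is strongly even. We will also need the following.

\begin{thm}[Hahn-Shi \cite{HS}]\label{thm:HS}
Regard $E_n$ as a cofree $C_2$-spectrum by means of $Z = \{\pm 1\}$. Then $E_n$ is Real oriented and strongly even.
\end{thm}

\begin{lem}\label{lem:even}
Let $X$ be strongly even.
\begin{enumerate}
\item If $\Sigma^{l\rho}X \rightarrow X$ is injective on underlying homotopy groups, then its cofiber is strongly even.
\item If $\pi_jX = 0$ for all $j$ between $i$ and $2i$ inclusive, then $\pi^{C_2}_iX = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
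The cofiber sequence $(C_2)_+ \rightarrow S^0 \rightarrow S^\sigma$ gives exact sequences
$$ \pi_{|V|+1} \rightarrow \pi^{C_2}_{V+\sigma} \rightarrow \pi^{C_2}_V \rightarrow \pi_{|V|} \rightarrow \pi^{C_2}_{V+\sigma-1} \rightarrow \pi^{C_2}_{V-1}. $$
Take $V = k\rho$. For any $C_2$-spectrum with $\pi^{C_2}_{*\rho-1} = 0$, we see that the restriction is injective, with cokernel $\pi^{C_2}_{(k+1)\rho-2}$. Thus $\pi^{C_2}_{*\rho-2}X = 0$, and so the cofiber in (1) has $\pi^{C_2}_{*\rho-1} = 0$. Its underlying homotopy groups are a quotient of $\pi_*X$, so they are even and its restriction maps are onto. This proves (1).

For (2), note that $\pi^{C_2}_{i+i\sigma}X = \pi_{2i}X = 0$. If $i \ge 0$, the exact sequences show that $\pi^{C_2}_{i+i\sigma}X \rightarrow \pi^{C_2}_iX$ is a composite of surjections. If $i < 0$, they show that $\pi^{C_2}_iX \rightarrow \pi^{C_2}_{i+i\sigma}X$ is a composite of injections.
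\end{proof}

For $i \ge 0$, let $v_i \in \pi_*MU$ be the coefficient of $x^{2^i}$ in the $2$-series of the universal formal group law, so that $v_0 = 2$.

\begin{lem}\label{lem:cofree}
Let $M$ be an $\MUR$-module up to homotopy on which some $\bar{v}_i$ acts invertibly. Then $M^{tC_2} \simeq *$, and $M^{C_2} \rightarrow M^{hC_2}$ is an equivalence.
\end{lem}

\begin{proof}
Geometric fixed points carry the formal group law of $\MUR$ to that of $MO$, whose $2$-series is zero \cite{HK}, \cite[Sec.~5]{HHR}. Hence $\bar{v}_i$ acts both invertibly and by zero on the homotopy groups of $\Phi^{C_2}M$ and of $M^{tC_2}$. Both spectra vanish, and the Tate square gives the result.
\end{proof}

In particular $E_n^{tZ} \simeq *$, because $v_n$ is a unit in $\pi_*E_n$ and its inverse lifts by Theorem~\ref{thm:HS}.

\section{The transfer at the prime $2$}\label{sec:transfer}

Let
$$ A = N_{C_2}^{C_4}\MUR $$
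be the $2$-local norm of Real bordism \cite{HHR}. It is a commutative $C_4$-ring spectrum whose restriction to $G' = C_2$ is $\MUR \wedge \MUR$. The two smash factors give two complex orientations $z_1$ and $z_2$. The generator $\gamma$ acts on them by
\begin{equation}\label{eq:gamma}
\gamma z_1 = z_2, \qquad \gamma z_2 = -c^*z_1,
\end{equation}
where $c$ is complex conjugation on $\mathbb{C}P^\infty$. The map $c$ induces the inverse of the formal group.

\begin{prop}\label{prop:twotransfer}
For every $n$, the ring spectrum $A$ satisfies the transfer hypothesis of Proposition~\ref{prop:upper}.
\end{prop}

\begin{proof}
Let $R = A \wedge E_n$, with its action of $C_4 \times Z$. The Tate spectrum $R^{tZ}$ is a module over $E_n^{tZ}$, so it vanishes. Homotopy fixed points for $Z$ therefore agree with homotopy orbits, both for $E_n$ and for $R$, and the natural map
$$ A \wedge N \rightarrow R^{hZ} $$
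is an equivalence of ring spectra with $C_4$-action.

We first show that some element of $\Lambda = \pi_0R$ has $C_4$-trace $1$. Let $x$ be a complex orientation of $E_n$, with formal group law $F$. Write $z_1 = \theta(x)$, where $\theta(x) = x + \cdots$ has coefficients in $\pi_*R$. The group $C_4$ fixes $x$, so (\ref{eq:gamma}) gives
$$ (\gamma^2\theta)(x) = -\theta([-1]_F(x)). $$
Use the periodicity class of $E_n$ to move all coefficients to degree $0$. Suppose that $\phi$ is a homomorphism from $\Lambda/2$ to a field with $\phi \circ \gamma^2 = \phi$. Over this field $\theta(x) = \theta([-1]_F(x))$, so $[2]_F(x) = 0$. This is impossible, since $v_n$ is a unit. Every non-trivial subgroup of $C_4$ contains $\gamma^2$, so Lemma~\ref{lem:CHR} applies to $\Lambda/2$.

We obtain $y_0 \in \Lambda$ whose trace has the form $1+2w$. The element $w$ is invariant, because $\Lambda$ is torsion free. Then
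$$ y = y_0(1-2w) + w^2 $$
has trace $(1-4w^2) + 4w^2 = 1$.

Now let $\Delta < C_4 \times Z$ be generated by $(\gamma^2, -1)$. As a spectrum with $\Delta$-action, $R$ is $\MUR \wedge \MUR \wedge E_n$ with the diagonal action. By Theorem~\ref{thm:HS} and (\ref{eq:thom}), $y$ lifts to an element $\bar{y} \in \pi_0R^{h\Delta}$. The elements of $C_4$ represent the cosets of $\Delta$, so
$$ \tr_\Delta^{C_4 \times Z}\bar{y} = \tr_{C_2 \times Z}^{C_4 \times Z}\left( \tr_\Delta^{C_2 \times Z}\bar{y} \right) $$
has image $1$ in $\pi_0R$. It is therefore a unit of $\pi_0(A \wedge N)^{hC_4}$. The right hand side exhibits it as a transfer from $\pi_0(A \wedge N)^{hC_2}$.
\end{proof}

\section{The gap at the prime $2$}\label{sec:gap}

Fix $m \ge 1$ and let $h = 2m$. Our detecting spectrum is the $E(h)$-localization of a form of $BP^{((C_4))}\langle m \rangle$ \cite{HHR}, \cite{BHSZ}. Lemmas~\ref{lem:generators} and \ref{lem:finite} are essentially contained in those papers, and we include proofs in order to fix generators. The use of local cohomology to produce a gap is modeled on the work of Hill and Meier \cite{HM} and of Greenlees and Meier \cite{GMeier}.

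\subsection*{A quotient of $A$}

The ring $\pi_*A = MU_*MU$ carries the universal strict isomorphism $g: F \rightarrow F'$, defined by $z_2 = g(z_1)$. By (\ref{eq:gamma}), we have $F' = \gamma_*F$ and
\begin{equation}\label{eq:composite}
(\gamma g)(g(x)) = -[-1]_F(x).
\end{equation}
The element $\gamma^2$ acts on $\pi_{2k}A$ by $(-1)^k$. We regard $\pi_*MU$ as a subring of $\pi_*A$ by means of $F$.

For $i$ not of the form $2^j-1$, choose a polynomial generator $x_i \in \pi_{2i}MU$ in the kernel of the map to $BP_*$ which classifies the universal $2$-typical formal group law. Then
$$ \pi_*A/(x_i, \gamma x_i) = BP_*BP = \ZZ_{(2)}[v_j, t_j \: : \: j \ge 1], $$
and over this quotient $g^{-1}(x) = \sum^F_{j \ge 0} t_jx^{2^j}$ with $t_0 = 1$ \cite[App.~A2]{Green}. Choose homogeneous lifts $t_j \in \pi_*A$.

\begin{lem}\label{lem:generators}
$\pi_*A$ is the polynomial ring over $\ZZ_{(2)}$ on the elements $x_i$, $\gamma x_i$, $t_j$, and $\gamma t_j$.
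\end{lem}

\begin{proof}
The ring $MU_*MU = MU_*[b_1, b_2, \ldots]$ is polynomial, with two generators in each positive even degree. We work modulo $2$ and decomposables. For $i \ne 2^j-1$, the Hurewicz image of $x_i$ is a generator, so $x_i + \gamma x_i \equiv b_i$. In degree $2(2^j-1)$ we may compute in $BP_*BP$, where
$$ g(x) \equiv x + \sum_{j \ge 1} t_jx^{2^j}, \qquad -[-1]_F(x) \equiv x + \sum_{j \ge 1} v_jx^{2^j}. $$
Thus (\ref{eq:composite}) gives $t_j + \gamma t_j \equiv v_j$.
\end{proof}

Using the method of twisted monoid rings \cite[Sec.~2.4]{HHR}, form the $C_4$-equivariant $A$-module
$$ B = S_2 \wedge A/(C_4 \cdot \bar{x}_i, \: C_4 \cdot \bar{t}_j \: : \: \text{all $i$, and $j > m$}). $$
As a $C_2$-spectrum, $B$ is obtained from $S_2 \wedge A$ by successively taking the cofibers of the elements $\bar{x}_i$, $\gamma\bar{x}_i$, $\bar{t}_j$, and $\gamma\bar{t}_j$ for $j > m$. By Lemmas~\ref{lem:generators} and \ref{lem:even}(1), it is strongly even, and its underlying homotopy groups are
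$$ P = \ZZ_2[t_1, \gamma t_1, \ldots, t_m, \gamma t_m]. $$

\begin{lem}\label{lem:finite}
The sequence $v_0, v_1, \ldots, v_h$ is regular in $P$. The radical of the ideal it generates is $(2, t_1, \gamma t_1, \ldots, t_m, \gamma t_m)$.
\end{lem}

\begin{proof}
Consider a homomorphism from $P/(v_0, \ldots, v_h)$ to a field. Over this field, $F$ and $F'$ are $2$-typical formal group laws of height greater than $h$, so they are additive below degree $2^{h+1}$. Taking inverses in (\ref{eq:composite}), we find that the composite of the polynomials
$$ \sum_{j=0}^m t_jx^{2^j} \quad \text{and} \quad \sum_{j=0}^m (\gamma t_j)x^{2^j} $$
is congruent to $x$ modulo $x^{2^{h+1}}$. This composite has degree at most $2^{2m} = 2^h$, so it equals $x$. Both polynomials therefore have degree $1$. This identifies the radical. It follows that $v_1, \ldots, v_h$ is a homogeneous system of parameters in the polynomial ring $P/2$, and such a system is a regular sequence.
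\end{proof}

\subsection*{The homotopy fixed points of $L_hB$}

Let
$$ Y = (B \wedge L_hS)^{hC_2}. $$
This is a spectrum with an action of $C_4/C_2$, and the unit of $A$ gives an equivariant map $u: S \rightarrow Y$.

\begin{thm}\label{thm:gap}
We have $\pi_0Y \cong \ZZ_2$, with $u$ corresponding to $1$, and
$$ \pi_iY = 0 \quad \text{for} \quad -(2^{m+2}-5) \le i \le -1. $$
\end{thm}

\begin{proof}
Regard $B$ as a $C_2$-equivariant $\MUR$-module. Let $\Gamma B$ be the smash product over $\MUR$ of $B$ with the fibers of the maps $\MUR \rightarrow \bar{v}_i^{-1}\MUR$, for $0 \le i \le h$. Define $\check{B}$ by the cofiber sequence
$$ \Gamma B \rightarrow B \rightarrow \check{B}. $$
On underlying spectra, $B \rightarrow \check{B}$ is the $E(h)$-localization \cite[Sec.~6]{GMay}. Moreover, $\check{B}$ is built in finitely many steps from modules on which some $\bar{v}_i$ is invertible. By Lemma~\ref{lem:cofree}, we have
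$$ Y \simeq \check{B}^{hC_2} \simeq \check{B}^{C_2}. $$

We have $\Gamma B = \Sigma^{-h-1}T$, where
$$ T = B/(\bar{v}_0^\infty, \ldots, \bar{v}_h^\infty) $$
is a sequential colimit of $\rho$-desuspensions of the quotients $B/(\bar{v}_0^k, \ldots, \bar{v}_h^k)$. By Lemmas~\ref{lem:finite} and \ref{lem:even}(1), $T$ is strongly even, and $\pi_*T$ is the top local cohomology module of $P$ at the ideal $(v_0, \ldots, v_h)$. Local cohomology depends only on the radical of the ideal, so
$$ \pi_*T \cong P/(2^\infty, t_1^\infty, (\gamma t_1)^\infty, \ldots, t_m^\infty, (\gamma t_m)^\infty). $$
This is concentrated in degrees at most $-2w$, where
$$ w = 2\sum_{j=1}^m (2^j-1) = 2^{m+2} - 4 - h. $$

Lemma~\ref{lem:even}(2) now shows that $\pi^{C_2}_iT = 0$ for $i > -w$, and that $\pi_i^{C_2}B = 0$ for $i < 0$. From the cofiber sequence
$$ B \rightarrow \check{B} \rightarrow \Sigma^{-h}T $$
we deduce that $\pi^{C_2}_iB \rightarrow \pi_iY$ is an isomorphism for $i > -w-h = 4-2^{m+2}$. Since $\pi_0^{C_2}B = \pi_0B = \ZZ_2$, the result follows.
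\end{proof}

\begin{cor}\label{cor:two}
Let $n = 2m+1$, and suppose that $2^{m+2}-5 \ge n^2$. Then $L_{n-1}S_2$ is not a retract of $L_{n-1}L_{K(n)}S$.
\end{cor}

\begin{proof}
Otherwise $b^{n^2+1}$ is null on $A \wedge L_hS_2$, by Propositions~\ref{prop:upper} and \ref{prop:twotransfer}. The map $S \rightarrow B \wedge L_hS$ factors equivariantly through this spectrum. Since $C$ is finite and $C_2$ acts trivially on it, we have
$$ (C^{\wedge r} \wedge B \wedge L_hS)^{hC_4} \simeq (C^{\wedge r} \wedge Y)^{h(C_4/C_2)}. $$
It follows that $b^{n^2+1}u = 0$. On the other hand, $\pi_0Y/2 = \FF_2$ is generated by $u$, and the action on it is necessarily trivial. Theorem~\ref{thm:gap} and Lemma~\ref{lem:gap} therefore show that $b^{n^2+1}u \ne 0$.
\end{proof}

\section{Tabulation of some heights at which splitting fails}\label{sec:table}

It remains to compare the length of the gap with $n^2$.

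\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (3)]
For $p = 2$, the inequality $2^{m+2}-5 \ge (2m+1)^2$ reads $123 \ge 121$ when $m = 5$. It persists for larger $m$, since at each step the left side more than doubles and the right side does not. Corollary~\ref{cor:two} gives (1).

For $p$ odd, let $f$ be the integer part of $n/(p-1)$. Then $f \ge 4$ and
$$ f(p-1) < n < (f+1)(p-1). $$
If $p = 3$, then $n = 2f+1$ and
$$ d(3,f) = 3^f+f-1 \ge (2f+1)^2. $$
If $p \ge 5$, the sum in the definition of $d(p,f)$ is less than $p^f/2$, and so
$$ d(p,f) \ge p^f \ge 5^{f-2}p^2 \ge (f+1)^2p^2 > n^2. $$
Corollary~\ref{cor:odd} gives (3).
\end{proof}

Table~\ref{tab} lists the first cases to which these arguments apply at small primes. For $p \ge 5$, Corollary~\ref{cor:odd} gives a few heights below the bound in Theorem~\ref{thm:main}. The heights of Remark~\ref{rmk:large} are not listed.

\begin{table}[ht]
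\begin{tabular}{c|c|c|c|c}
$p$ & $n$ & detecting spectrum & gap & $n^2$ \\
\hline
2 & 11 & $L_{10}B$, $m = 5$ & 123 & 121 \\
2 & 13 & $L_{12}B$, $m = 6$ & 251 & 169 \\
3 & 3 & $L_2S$ (the class $\beta_1^5$) & & 9 \\
3 & 9 & $E_8$ & 84 & 81 \\
3 & 11 & $E_{10}$ & 247 & 121 \\
5 & 13 & $E_{12}$ & 189 & 169 \\
5 & 17--19 & $E_{16}$ & 940 & $\le 361$ \\
7 & 19--23 & $E_{18}$ & 573 & $\le 529$ \\
\end{tabular}
\medskip
\caption{Some counterexamples to weak chromatic splitting. The gap is that of the associated spectrum $Y$.}\label{tab}
\end{table}

At the primes $2$ and $3$, the only odd heights greater than $1$ which these arguments leave undecided are $3$, $5$, $7$, and $9$ for $p = 2$, and $5$ and $7$ for $p = 3$.

\end{document}
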